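\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ti}{\mathrm{ti}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\Tro}{\mathrm{Tr}_\Omega}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Translational symmetry in the BCS model at weak coupling]{Absence of translational symmetry breaking in the BCS model at weak coupling}
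\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periodic BCS functional in two and three dimensions with a pair interaction of arbitrary symmetry. At weak coupling we prove that, whatever the period, all minimizers are translation-invariant for $T\ge T_c(T_c/\mu)^{1/200}$. This is all but an exponentially small fraction of the superconducting temperature range. The pairing channel may have any degeneracy, so that $d$-wave and higher pairing in three dimensions is included. For non-degenerate channels the result extends to zero temperature. The main tool is a local density inequality for the Bogoliubov--de Gennes free energy.
\end{abstract}

\maketitle

\section{Introduction}

The theory of Bardeen, Cooper and Schrieffer \cite{BCS57} explains superconductivity in metals, and superfluidity in cold Fermi gases, by the pairing of fermions near the Fermi surface. In its variational form it asks for the minimizers of a non-convex free energy, the BCS functional. For translation-invariant states the Euler--Lagrange equation of this functional is the gap equation
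\begin{equation}\label{eq:gap0}
\hat\Delta(p)=-\frac{\lambda}{(2\pi)^d}\int_{\R^d}\hat V(p-p')\frac{\hat\Delta(p')}{K_T^\Delta(p')}\,dp',\qquad
K_T^\Delta=\frac{E_\Delta}{\tanh(E_\Delta/2T)},
\end{equation}
where $\lambda V$ is the pair interaction and $E_\Delta(p)=((p^2-\mu)^2+|\hat\Delta(p)|^2)^{1/2}$. Its critical temperature $T_c$ was characterized in \cite{HHSS08}. The weak coupling limit $\lambda\to0$, which is the regime for which the theory was made, has been analyzed in \cite{FHNS07,HS08,HLR23,HL23}. For the relation to Ginzburg--Landau theory see \cite{FHSS12,FL16,FHO26}, and for a review see \cite{HS16}.

Eq.~\eqref{eq:gap0} describes the equilibrium state only if the translational symmetry is not spontaneously broken. In mean-field theories of this kind that cannot be taken for granted \cite{BLS94}. It is known to be true if $\hat V\le0$ \cite{HS16}. Deuchert, Geisinger, Hainzl and Loss \cite{DGHL18} proved it for radial $V$ in an interval below $T_c$, in two dimensions for a single pair of angular momenta and in three dimensions for $s$-wave pairing. As Roos \cite{Roos24} observed, they also need the ground state of $K^0_{T_c}+\lambda V$ to be even. These results rest on the operator inequality $K_T^\Delta+\lambda V\ge0$. It is shown in \cite{DGHL18} that, for radial $V$, this inequality is false whenever $|\hat\Delta|$ is not radial. No spherical harmonic of positive degree on the two-sphere has constant modulus, so this is a real obstruction for the anisotropic three-dimensional superfluids of \cite{AM61,FL16}.

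In this paper we remove the obstruction at weak coupling. We prove that translational symmetry is unbroken for every pairing symmetry, uniformly in the period, down to a temperature that is exponentially small compared with $T_c$. Instead of comparing a state with one fixed translation-invariant minimizer, we compare it at each point of space with the translation-invariant state that has the local value of the gap function. We show that the spatial variation of the gap function costs free energy relative to this local density approximation. Along a straight line this is a bound on the Lyapunov exponent of a one-dimensional Dirac operator. The reduction to straight lines is made with an error that is quadratic in the gradient, which is why the conclusion is exact and not only asymptotic.

The description of a superconductor by Dirac operators on lines is the quasiclassical theory of \cite{Eil68}. The Riccati equation and the formula for the free energy that we use on a line are known in physics \cite{SM95,KKSL98,KS99}, and are related to the formula of \cite{JM82} for the derivative of the Lyapunov exponent. The bound of a growth rate by the largest eigenvalue of the coefficient matrix is classical. What is new here is their use for the full BCS functional, with errors controlled by the gradient and a priori bounds that do not depend on the period.

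\section{Main Results}

Let $d\in\{2,3\}$ and let $\mathcal L\subset\R^d$ be a Bravais lattice with unit cell $\Omega$. We write $\fint$ for the average over $\Omega$, and $\Tro[A]=|\Omega|^{-1}\mathrm{Tr}[1_\Omega A1_\Omega]$ for the trace per unit volume of an $\mathcal L$-periodic operator. As in \cite{FHSS12,DGHL18}, a BCS state is an $\mathcal L$-periodic self-adjoint operator
\[
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{pmatrix},\qquad 0\le\Gamma\le1,
\]
on $L^2(\R^d)\oplus L^2(\R^d)$. It is admissible, $\Gamma\in\D$, if $\Tro[(1-\nabla^2)\gamma]<\infty$.

We identify operators with their kernels and use the variables $X=(x+y)/2$ and $r=x-y$. The pair wave function $\alpha(X,r)$ is periodic in $X$ and even in $r$. It belongs to $\HH=L^2(\Omega;\hh)$, where $\hh$ is the space of even functions in $L^2(\R^d)$ and $\Omega$ carries the normalized measure. The norms of $\HH$ and $\hh$ are denoted by $\|\cdot\|_2$ and $|\cdot|_\hh$, and the operator norm by $\|\cdot\|$. For $\phi\in\HH$ we write $\phi(X,r)=\sum_qe^{iq\cdot X}\phi_q(r)$, with $q$ in the dual lattice. A hat denotes the Fourier transform in $r$, $\hat f(p)=\int e^{-ip\cdot r}f(r)\,dr$.

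Let $\mu>0$, $h=-\nabla^2-\mu$ and $\xi(p)=p^2-\mu$. The BCS functional at temperature $T\ge0$ and coupling $\lambda>0$ is
\[
\F(\Gamma)=\F_0(\Gamma)+\lambda\langle\alpha,V\alpha\rangle,\qquad \F_0(\Gamma)=\Tro[h\gamma]-TS(\Gamma),
\]
where $V$ acts as multiplication by $V(r)$ and $S(\Gamma)=-\frac12\Tro[\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma)]$. Throughout the paper, $V$ is real and even, and
\[
|V(r)|\le C_N\langle r\rangle^{-N}\quad\text{for every }N,\qquad \langle r\rangle=(1+r^2)^{1/2}.
\]
It need not be radial, continuous or of one sign.

The restriction of $\F$ to states that commute with all translations is denoted by $\F^\ti$. It does not depend on $\mathcal L$. We write $F(T)=\inf\F$ and $F^\ti(T)=\inf\F^\ti$. With $K_T=h/\tanh(h/2T)$, the critical temperature of $\F^\ti$ is \cite{HHSS08}
\[
T_c=\inf\{T\ge0\mid K_T+\lambda V\ge0\text{ on }\hh\}.
\]
At weak coupling it is governed by the compact operator
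\[
(\mathcal V_\mu Y)(k)=\frac{\mu^{d/2-1}}{(2\pi)^d}\int_\Sp\hat V(\sqrt\mu(k-k'))Y(k')\,dk'
\]
on the unit sphere $\Sp\subset\R^d$. Let $e_\mu$ be the bottom of its spectrum on even functions. We make the usual assumption $e_\mu<0$, which holds, for instance, if $V\le0$ and $V\not\equiv0$. Then $\lambda\log(\mu/T_c)\to1/|e_\mu|$ as $\lambda\to0$; see \cite{FHNS07,HLR23} and Lemma~\ref{lem:inv} below. We set
\[
T_*=T_c\,(T_c/\mu)^{1/200}.
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, $\mu>0$ and $e_\mu<0$. There are $\lambda_0>0$ and $C$, depending only on $V$ and $\mu$, such that the following holds for all $0<\lambda<\lambda_0$ and all lattices $\mathcal L$. For every $T\ge T_*$ the functional $\F$ attains its minimum, and all its minimizers are translation-invariant. For $0\le T<T_*$,
\begin{equation}\label{eq:low}
0\le F^\ti(T)-F(T)\le CT_*^2 .
\end{equation}
\end{theorem}

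\begin{remark}
It is essential that $\lambda_0$ does not depend on $\mathcal L$. The natural length of a modulation is the coherence length $\sqrt\mu/T_c$, which is exponentially large in $1/\lambda$. The theorem allows cells of this and of any larger size.
\end{remark}

\begin{remark}
Nothing is assumed about the multiplicity of $e_\mu$, the zeros of the gap function, or the set of minimizers of $\F^\ti$. For $d=3$ and radial $V$, the eigenvalue of $\mathcal V_\mu$ with angular momentum $l$ is proportional to $\int V(r)j_l(\sqrt\mu|r|)^2dr$, where $j_l$ is the spherical Bessel function. A narrow well at $|r|=\pi/\sqrt\mu$ therefore gives five-fold degenerate $d$-wave pairing, to which Theorem~\ref{thm:main} applies.
\end{remark}

\begin{remark}
The operator $\mathcal V_\mu$ may have odd eigenfunctions below $e_\mu$. Together with \cite{HHSS08}, Theorem~\ref{thm:main} shows that the normal state minimizes $\F$ if and only if $T\ge T_c$. The question of a unique critical temperature, raised in \cite{Roos24}, thus has a positive answer at weak coupling for $d=2,3$ and our class of potentials.
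\end{remark}

\begin{remark}
The ratio $T_*/T_c$ is exponentially small in $1/\lambda$, and the exponent $1/200$ is not optimized. Below $T_*$ the condensation energy is at least $T_c^{2+o(1)}$, see \eqref{eq:trial}. The error in \eqref{eq:low} is exponentially small in comparison.
\end{remark}

If the pairing channel is not degenerate, or is degenerate only in the way considered in \cite{DGHL18}, the remaining temperatures can be reached with the criterion of that paper.

\begin{theorem}\label{thm:zero}
In the situation of Theorem~\ref{thm:main}, assume that $V$ decays exponentially and that $e_\mu$ is the lowest eigenvalue of $\mathcal V_\mu$ on all of $L^2(\Sp)$. Assume further that it is simple there, or that $d=2$, $V$ is radial and it has multiplicity two. Then, after decreasing $\lambda_0$, the functional $\F$ attains its minimum for all $T\ge0$ and all $\mathcal L$, and all its minimizers are translation-invariant.
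\end{theorem}

\begin{remark}
For the other channels we prove only \eqref{eq:low} when $T<T_*$. Whether the minimizers are exactly translation-invariant in this window remains open.
\end{remark}

The key to Theorem~\ref{thm:main} is an inequality for the free energy in an external pairing field $\Delta\in\HH$,
\[
\Phi(\Delta)=\inf_{\Gamma\in\D}\big\{\F_0(\Gamma)+\Re\langle\Delta,\alpha\rangle\big\}.
\]
For fixed $X$ we denote by $\Delta^X$ the translation-invariant field $r\mapsto\Delta(X,r)$. Let $v=|V|^{1/2}$. For $\chi\in\HH$ and $Q_0>0$ we define
\[
[\chi]^2=\sum_{|q|\le Q_0}\int_\Sp|k\cdot q|^2\,|\widehat{v\chi_q}(k)|^2\,dk .
\]

\begin{proposition}[Local density inequality]\label{prop:lda}
Let $\mu=1$, $0<T\le Q_0\le Q$ and $Q^2\le T$. Let $\chi\in\HH$ satisfy $\sup_X|\chi(X)|_\hh\le Q_0$ and $\chi_q=0$ for $|q|>Q$, and put $\Delta=v\chi$. Then, with $c,C>0$ depending only on $V$,
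\[
\Phi(\Delta)-\fint\Phi(\Delta^X)\,dX\ \ge\ \frac{c}{Q_0^2}[\chi]^2-C\frac{Q^4}{T^5}\|\nabla_X\chi\|_2^2 .
\]
\end{proposition}

The field need not be small compared with $T$. When $Q_0$ and $Q$ are comparable to $T$, the coefficients of the two terms on the right are of order $T^{-2}$ and $T^{-1}$.

\section{Preparations}

By scaling we take $\mu=1$ from now on. The constants $c,C>0$ do not depend on $\lambda$, $T$ or $\mathcal L$ unless we say so, and $\lambda$ is assumed to be small. We set
\[
\tau=e^{-1/(\lambda|e_\mu|)},\qquad\kappa=\tfrac1{160},\qquad\eta_0=\tau^{1-\kappa}.
\]
Let $J=1$ where $V\ge0$ and $J=-1$ elsewhere, so that $V=Jv^2$, and let $\Pi_\pm=(1\pm J)/2$.

For a periodic operator we write $\|A\|_2^2=\Tro[A^*A]$, in agreement with the norm of $\HH$. We also need the uniformly local norms
\[
\|\phi\|_\ul^2=\sup_{Y\in\R^d}\int_{|X-Y|\le1}\int_{\R^d}|\phi(X,r)|^2\,dr\,dX,\qquad
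\tn{A}=\sup_{B,B'}\|1_BA1_{B'}\|_{\mathrm{HS}},
\]
where $B,B'$ run over unit cubes. The first is finite for every $\phi\in\HH$. By decomposing into cubes and using the decay of $v$, one finds
\begin{equation}\label{eq:ul}
\|v\phi\|\le C\|\phi\|_\ul,\qquad\|vA\|_\ul\le C\tn{A}.
\end{equation}
Here multiplication by $v$ always means multiplication of the kernel by $v(r)$.

For a bounded $\Delta\in\HH$ let
\[
H_\Delta=h\sigma_3+\delta,\qquad\delta=\begin{pmatrix}0&\Delta\\ \overline\Delta&0\end{pmatrix},\qquad
R_\omega=(i\omega-H_\Delta)^{-1},\qquad R^0_\omega=(i\omega-H_0)^{-1}.
\]
For $T>0$ the Gibbs state is
\begin{equation}\label{eq:mats}
\Gamma_\Delta=\frac1{1+e^{H_\Delta/T}}=\frac12+T\sum_{\omega}R_\omega ,
\end{equation}
where the sum runs symmetrically over the Matsubara frequencies $\omega\in\pi T(2\Z+1)$. Its off-diagonal entry is called $\alpha_\Delta$. If $\Delta$ is translation-invariant, then $\hat\alpha_\Delta=-\hat\Delta/(2K_T^\Delta)$. We shall often use that
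\begin{equation}\label{eq:rho}
\rho(\omega):=\int_{\R^d}\frac{dp}{\omega^2+\xi(p)^2}\le C\begin{cases}|\omega|^{-1},&|\omega|\le1,\\ |\omega|^{-1/2},&|\omega|\ge1.\end{cases}
\end{equation}

\begin{lemma}\label{lem:min}
Let $T>0$. For bounded $\Delta\in\HH$, the infimum $\Phi(\Delta)$ is attained exactly at $\Gamma_\Delta$. The functional $\F$ attains its minimum. If $\Gamma$ is a minimizer and $\phi=2\lambda Jv\alpha$, then $\Gamma=\Gamma_{v\phi}$. In particular,
\begin{equation}\label{eq:gap}
\phi=2\lambda Jv\,\alpha_{v\phi}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof constants may depend on all parameters. The difference $\F_0(\Gamma)-\F_0(\Gamma_0)$ is $T/2$ times the relative entropy with respect to the normal state $\Gamma_0$. Hence $\F_0$ is strictly convex and weakly lower semicontinuous. Comparison with a free gas of dispersion $h-\frac12(1-\nabla^2)$ gives $\F_0(\Gamma)\ge\frac12\Tro[(1-\nabla^2)\gamma]-C$. Since $\alpha\overline\alpha\le\gamma$, the interaction is bounded below by $-C\Tro[\gamma]$, which can be absorbed in the same way. Along a minimizing sequence for $\F$, the kinetic energy is therefore bounded, and $\alpha$ is bounded in $H^1(\Omega\times\R^d)$. The interaction is weakly continuous in this space, so a minimizer exists.

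Let $\Delta_N=1_{|p|\le N}\Delta1_{|p|\le N}$. This operator has finite rank in each Bloch fiber, and for it the first claim is the Gibbs variational principle. As the Fermi function is Lipschitz, $\|\Gamma_{\Delta_N}-\Gamma_\Delta\|_2\le C\|\Delta_N-\Delta\|_2\to0$. By the kinetic energy bound and lower semicontinuity, $\Gamma_\Delta$ is admissible and attains $\Phi(\Delta)$. Uniqueness follows from strict convexity.

Finally, let $\Gamma$ minimize $\F$ and let $\Delta=2\lambda V\alpha=v\phi$, which is bounded by \eqref{eq:ul}. Insert $\Gamma+t(\Gamma'-\Gamma)$ into $\F$, use the convexity of $\F_0$, and let $t\downarrow0$. This shows that $\Gamma$ attains $\Phi(\Delta)$.
\end{proof}

It follows that $\Phi$ is concave and that $\frac d{dt}\Phi(t\Delta)=\Re\langle\Delta,\alpha_{t\Delta}\rangle$. For any $\chi\in\HH$ and $\Gamma\in\D$, with $\phi=2\lambda Jv\alpha$, completing the square gives
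\begin{equation}\label{eq:square}
\F(\Gamma)\ge\Phi(v\chi)-\frac1{4\lambda}\langle\chi,J\chi\rangle+\frac1{4\lambda}\langle\phi-\chi,J(\phi-\chi)\rangle ,
\end{equation}
with equality if $\Gamma=\Gamma_{v\chi}$.

We next study the linear part of \eqref{eq:gap}. With $G_\omega=(i\omega-h)^{-1}$ we have $[R^0_\omega\delta R^0_\omega]_{12}=-G_\omega\Delta G_{-\omega}$. For $0<T\le\eta$ define
\[
L_{T,\eta}\phi=2T\sum_{|\omega|\ge\eta}v\big[G_\omega(v\phi)G_{-\omega}\big].
\]
Let $\RR\chi=(2\pi)^{-d/2}\widehat{v\chi}|_\Sp$, so that $\RR J\RR^*=\mathcal V_\mu$. For $k\in\Sp$ let $P_k$ be the rank-one operator on $\hh$ with kernel $(2\pi)^{-d}v(r)\cos(k\cdot r)\cos(k\cdot r')v(r')$. Then $\int_\Sp P_k\,dk=\RR^*\RR$ on $\hh$. Up to a bounded error, $L_{T,\eta}$ is an average along rays:
\[
(B_\eta\phi)(X)=\int_{1\le|Z|\le1/\eta}|Z|^{-d}P_{Z/|Z|}\,\phi(X-Z)\,dZ .
\]

\begin{lemma}\label{lem:ray}
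For $0<T\le\eta$, the operator $L_{T,\eta}-B_\eta$ is a convolution in $X$ with an operator-valued kernel $A(Z)$ such that $\int\|A(Z)\|\,dZ\le C$. In particular, it is uniformly bounded with respect to $\|\cdot\|_2$ and $\|\cdot\|_\ul$.
\end{lemma}

\begin{proof}
For $\omega>0$ let $z=\sqrt{1+i\omega}$. The kernel of $G_\omega$ is $-e^{iz|x|}/(4\pi|x|)$ for $d=3$ and $-\frac i4H_0^{(1)}(z|x|)$ for $d=2$, and $G_{-\omega}=\overline{G_\omega}$. The term with frequency $\omega$ is a convolution in $X$. Its kernel at $Z$ is the operator $v(r)k_\omega(Z,r-r')v(r')$, where
\[
k_\omega(Z,s)=G_\omega(Z+s/2)\overline{G_\omega(Z-s/2)} .
\]
By the Schur test, an operator $v(r)k(r-r')v(r')$ has norm at most $C_N\int\langle s\rangle^{-N}|k(s)|\,ds$.

For $\omega>1$ we have $\iint|k_\omega|=\|G_\omega\|_{L^1}^2\le C\omega^{-2}$, so these frequencies contribute $O(1)$ in total. For $0<\omega\le1$ we have $|G_\omega(x)|\le C|x|^{(1-d)/2}$. The regions $|Z|\le1$ and $|s|\ge|Z|$ thus contribute $O(1)$ for each $\omega$. In the remaining region we use $\Re z=1+O(\omega^2)$, $\Im z=\omega/2+O(\omega^3)$, the asymptotics of $H_0^{(1)}$, and $|Z\pm s/2|=|Z|\pm s\cdot Z/(2|Z|)+O(s^2/|Z|)$. This gives
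\[
k_\omega(Z,s)=\frac{|Z|^{1-d}}{4(2\pi)^{d-1}}\Big[e^{-\omega|Z|}e^{is\cdot Z/|Z|}+O\Big(\langle s\rangle^2(\omega+|Z|^{-1})e^{-c\omega|Z|}\Big)\Big].
\]
The error contributes at most $C(1+\log(1/\omega))$, and $T\sum_{0<\omega\le1}(1+\log(1/\omega))\le C$.

In the main term we may remove the restriction $|s|\le|Z|$ at a cost $O(1)$. After summing over $\pm\omega$ it acts on even functions as $|Z|^{1-d}m(|Z|)P_{Z/|Z|}$, where $m(t)=2\pi T\sum_{\eta\le\omega\le1}e^{-\omega t}$. For $\eta\le1$ the function $m(t)$ differs from $\int_\eta^1e^{-\omega t}d\omega$ by at most $CTe^{-\eta t}$. Hence $\int_1^\infty|m(t)-t^{-1}1_{t\le1/\eta}|\,dt\le C$. For $\eta>1$ both $m$ and $B_\eta$ vanish.
\end{proof}

\begin{lemma}\label{lem:inv}
For $\eta\ge\eta_0$ we have $\|(1+\lambda JB_\eta)^{-1}\|\le C$, both on $\HH$ and on $L^2(\R^d;\hh)$. Moreover,
\begin{equation}\label{eq:KT}
vK_T^{-1}v=\log(1/T)\,\RR^*\RR+O(1)\quad\text{on }\hh\qquad(0<T\le1),
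\end{equation}
and $T_c=\tau^{1+o(1)}$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
We may assume $\eta\le1$. At total momentum $q$ the operator $B_\eta$ acts as $\RR^*b\RR$, where $b$ is multiplication by
\[
b(k)=\int_1^{1/\eta}\cos(tk\cdot q)\frac{dt}t,\qquad -C\le b(k)\le\log(1/\eta)\le\frac{1-\kappa}{\lambda|e_\mu|}.
\]
Let $A=b_+^{1/2}\RR$, where $b_+$ is the positive part of $b$. On even functions, $\lambda AJA^*=\lambda b_+^{1/2}\mathcal V_\mu b_+^{1/2}\ge-(1-\kappa)$. Since $\lambda\|A\|^2\le C$, the operator
\[
(1+\lambda JA^*A)^{-1}=1-\lambda JA^*(1+\lambda AJA^*)^{-1}A
\]
is uniformly bounded. The negative part of $b$ is a perturbation of size $O(\lambda)$. This proves the first claim.

On translation-invariant fields $L_{T,T}=vK_T^{-1}v$, so \eqref{eq:KT} follows from Lemma~\ref{lem:ray}. Call this operator $A_T$. By the Birman--Schwinger principle, $K_T+\lambda V\ge0$ on $\hh$ if and only if $\lambda A_T^{1/2}JA_T^{1/2}\ge-1$. Since $A_T^{1/2}=(\log(1/T))^{1/2}|\RR|+O(1)$, the bottom of the spectrum of $A_T^{1/2}JA_T^{1/2}$ is $(e_\mu+o(1))\log(1/T)$ as $T\to0$. This gives the last claim.
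\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:zero}}

To apply Proposition~\ref{prop:lda} we need two properties of solutions of the gap equation. They have to be small everywhere, and not just on average. In addition, the seminorm $[\phi]$, which sees only small total momenta and relative momenta on the Fermi sphere, has to control the full gradient.

\begin{proposition}\label{prop:size}
Let $T>0$ and let $\phi\in\HH$ solve \eqref{eq:gap}. If $T\ge\eta_0$, then $\phi=0$. Otherwise $\|\phi\|_\ul+\|v\phi\|\le C\lambda^{1/2}\eta_0$.
\end{proposition}

\begin{proof}
Put $\Delta=v\phi$, $m=\|\phi\|_\ul$ and $\eta=\max\{T,\|\Delta\|,\eta_0\}$.

\emph{Step 1: linearization.} For a unit cube $B$ we have $\|1_BR_\omega^0\|_{\mathrm{HS}}^2\le C\rho(\omega)$. Using this on both sides if $|\omega|\le1$, and on one side if $|\omega|\ge1$, we obtain from \eqref{eq:rho} that
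\begin{equation}\label{eq:sandwich}
\tn{R^0_\omega AR^0_{\pm\omega}}\le C\|A\|/|\omega|
\end{equation}
for every bounded $A$. Let $\Gamma^\eta$ be the Gibbs state of $H_\Delta$ at temperature $\eta$. The Fermi functions at the temperatures $T$ and $\eta$ differ by at most $e^{-|x|/\eta}\le C\eta^2/(\eta^2+x^2)$. Since $R_\eta=R^0_\eta(1+\delta R_\eta)$ and $\|\delta\|\le\eta$, it follows that $\Gamma_\Delta-\Gamma^\eta=\eta^2R^0_\eta AR^0_{-\eta}$ with $\|A\|\le C$. Hence $\tn{\Gamma_\Delta-\Gamma^\eta}\le C\eta$. If $\eta=T$, this difference vanishes.

In the representation \eqref{eq:mats} of $\Gamma^\eta$ we insert $R=R^0+R^0\delta R^0+R^0\delta R\delta R^0$. By \eqref{eq:sandwich}, the last term contributes at most $C\eta\sum_\omega\|\Delta\|^2\omega^{-2}\le C\|\Delta\|$ in the norm $\tn{\cdot}$. The second term contributes $-L_{\eta,\eta}\phi$ to $2v\alpha$. With \eqref{eq:ul} and Lemma~\ref{lem:ray} we arrive at
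\begin{equation}\label{eq:lin}
(1+\lambda JB_\eta)\phi=\lambda f,\qquad\|f\|_\ul\le C\big(m+\eta1_{\eta>T}\big).
\end{equation}

\emph{Step 2: a weighted estimate.} We claim that $m\le C\lambda^{1/2}\|f\|_\ul$. This is clear for $\eta>1$, so let $\eta\le1$. For $0<\nu\le1/2$ put
\[
w(X)=\langle X\rangle^{-a}\langle\eta X\rangle^{-1/2},\qquad a=(d-\nu)/2 .
\]
Then $\int w^2\le C\eta^{-\nu}/\nu$. We show that, on $L^2(\R^d;\hh)$,
\begin{equation}\label{eq:comm}
\|wB_\eta w^{-1}-B_\eta\|\le C/\nu .
\end{equation}
The kernel of this operator is supported in $1\le|X-Y|\le1/\eta$, and there its norm is at most
\[
C\eta|X-Y|^{1-d}+C\langle X-Y\rangle^{-d}\big|(\langle Y\rangle/\langle X\rangle)^a-1\big| .
\]
The first term defines an operator of norm $O(1)$. The second is bounded by a constant times
\[
\begin{cases}
\langle Y\rangle^{a-d}\langle X\rangle^{-a}&\text{if }\langle Y\rangle\ge2\langle X\rangle,\\
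\langle X\rangle^{-d}&\text{if }\langle Y\rangle\le\langle X\rangle/2,\\
\langle X-Y\rangle^{1-d}\langle X\rangle^{-1}&\text{otherwise}.
\end{cases}
\]
The Schur test with the function $\langle X\rangle^{-d/2}$ gives the bound $C/\nu$ in the first case and $C$ in the other two. This proves \eqref{eq:comm}.

Now multiply \eqref{eq:lin} by $w$. By Lemma~\ref{lem:inv} and \eqref{eq:comm},
\[
\|w\phi\|_{L^2}\le C\lambda\|wf\|_{L^2}+C\lambda\nu^{-1}\|w\phi\|_{L^2},
\]
and all terms are finite. We choose $\nu$ to be a large constant times $\lambda$, so that the last term can be absorbed. Then $\eta^{-\nu}\le\tau^{-\nu}\le C$, and $\|w\phi\|_{L^2}\le C\lambda^{1/2}\|f\|_\ul$. The weight can be centered at any point, and the claim follows.

\emph{Step 3.} For small $\lambda$ we conclude that $\|\Delta\|\le Cm\le C\lambda^{1/2}\eta1_{\eta>T}$. In particular $\|\Delta\|<\eta$, so $\eta=\max\{T,\eta_0\}$. Both statements follow.
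\end{proof}

From now on we fix
\begin{equation}\label{eq:scales}
\epsilon=\tau^{4\kappa},\qquad Q_0=\eta_0\epsilon^{-4}=\tau^{1-17\kappa},\qquad Q=\tau^{5/6}.
\end{equation}

\begin{proposition}\label{prop:grad}
Let $\tau^{1+\kappa}\le T\le\eta_0$ and let $\phi\in\HH$ solve \eqref{eq:gap}. Then $\nabla_X\phi$ is square integrable and $\|\nabla_X\phi\|_2^2\le\epsilon^{-3}[\phi]^2$.
\end{proposition}

\begin{proof}
Write $\eta=\eta_0$. A translate $\phi'=\phi(\cdot+a)$ also solves \eqref{eq:gap}. We mark the quantities belonging to it by a prime, and put $\psi=\phi'-\phi$ and $W=v\psi$. Then
\begin{equation}\label{eq:diff}
\psi=2\lambda Jv\;T\sum_\omega\big[R'_\omega(\delta'-\delta)R_\omega\big]_{12}.
\end{equation}
Let $E_\omega=(h^2+\omega^2)^{1/2}$ and
\[
\|W\|_{(\omega)}^2:=\|E_\omega^{-1/2}WE_\omega^{-1/2}\|_2^2=\sum_q\int\frac{|\hat W_q(p)|^2}{E_\omega(p+q/2)E_\omega(p-q/2)}\frac{dp}{(2\pi)^d}.
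\]
For every $\chi\in\HH$ we have $|\widehat{v\chi_q}|\le C|\chi_q|_\hh$, and hence $\|v\chi\|_{(\omega)}^2\le C\rho(\omega)\|\chi\|_2^2$.

By Proposition~\ref{prop:size}, $\|\delta\|\le\eta$. For $|\omega|\ge\eta$ we use $R_\omega-R^0_\omega=R^0_\omega(\delta+\delta R_\omega\delta)R^0_\omega$. For $|\omega|<\eta$ we use $R_\omega=R^0_\eta+R^0_\eta(U+UR_\omega U)R^0_\eta$, with $U=\delta+i(\eta-\omega)$. This gives
\begin{align*}
\|E_\omega^{1/2}(R_\omega-R^0_\omega)E_\omega^{1/2}\|&\le2\eta/|\omega|&&(|\omega|\ge\eta),\\
\|E_\eta^{1/2}R_\omega E_\eta^{1/2}\|&\le C\eta/|\omega|&&(|\omega|<\eta),
\end{align*}
and the same for $R'_\omega$. We test \eqref{eq:diff} against a unit vector of $\HH$. For $|\omega|\ge\eta$ we replace both resolvents by $R^0_\omega$, at a total cost of at most $C\lambda T\sum_{|\omega|\ge\eta}\eta|\omega|^{-1}\rho(\omega)\|\psi\|_2\le C\lambda\|\psi\|_2$. The frequencies $|\omega|<\eta$ contribute at most $C\lambda T\sum_\omega(\eta/\omega)^2\eta^{-1/2}\|W\|_{(\eta)}$. By Lemma~\ref{lem:ray},
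\[
\|(1+\lambda JB_\eta)\psi\|_2\le C\lambda\|\psi\|_2+C\lambda(\eta/T)\,\eta^{1/2}\|W\|_{(\eta)} .
\]
Since $(\eta/T)^2\le\epsilon^{-1}$, Lemma~\ref{lem:inv} yields
\begin{equation}\label{eq:psi}
\|\psi\|_2^2\le C\lambda^2\epsilon^{-1}\sum_qw_q,\qquad w_q=\eta\int\frac{|\hat W_q(p)|^2\,dp}{E_\eta(p+q/2)E_\eta(p-q/2)} .
\end{equation}

The larger of the two factors in the denominator is at least $|p\cdot q|$. Therefore
\[
w_q\le C\eta|\psi_q|_\hh^2\sum_\pm\int\frac{dp}{E_\eta(p)^{7/4}\,|(p\pm q/2)\cdot q|^{1/4}}\le C(\eta/|q|)^{1/4}|\psi_q|_\hh^2 .
\]
Here we used that $\int_\Sp|k_1-t|^{-1/4}dk$ is bounded uniformly in $t\in\R$. For $|q|>Q_0$ we obtain $w_q\le C\epsilon|\psi_q|_\hh^2$.

For $0<|q|\le Q_0$ we use the Cauchy--Schwarz inequality and the Lipschitz bound $|\nabla\hat W_q|\le C|\psi_q|_\hh$ to get
\[
w_q\le\eta\sum_\pm\int\frac{|\hat W_q(p\pm q/2)|^2}{\xi(p)^2+\eta^2}\,dp\le C\int_\Sp|\hat W_q|^2dk+C(Q_0^2+\eta)|\psi_q|_\hh^2 .
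\]
The set of $k\in\Sp$ with $|k\cdot q|\le\epsilon|q|$ has measure at most $C\epsilon$, and $Q_0^2+\eta\le2\epsilon$. Thus
\[
w_q\le C\epsilon^{-2}\int_\Sp\frac{|k\cdot q|^2}{|q|^2}|\hat W_q(k)|^2dk+C\epsilon|\psi_q|_\hh^2 .
\]
Finally, $\psi_0=0$. We insert these bounds into \eqref{eq:psi} and absorb the terms $C\lambda^2|\psi_q|_\hh^2$. This gives
\[
\sum_q|e^{iq\cdot a}-1|^2|\phi_q|_\hh^2\le\epsilon^{-3}\sum_{0<|q|\le Q_0}\frac{|e^{iq\cdot a}-1|^2}{|q|^2}\int_\Sp|k\cdot q|^2|\widehat{v\phi_q}(k)|^2dk .
\]
Divide by $|a|^2$, let $a\to0$ along the coordinate axes, and sum over the axes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:inv}, $T_*\ge\tau^{1+\kappa}$ for small $\lambda$. Let $T\ge T_*$, let $\Gamma$ be a minimizer of $\F$, and let $\phi=2\lambda Jv\alpha$. Since $\Gamma=\Gamma_{v\phi}$, it suffices to show that $\phi$ does not depend on $X$. By Proposition~\ref{prop:size} we may assume $T<\eta_0$. We put $\E=\|\nabla_X\phi\|_2$.

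We shall use \eqref{eq:square} with a suitable $\chi$. As $J$ is indefinite, the attractive and repulsive parts of $\chi$ have to be chosen differently. For $u\in\hh$ let $Y(u)=2\lambda Jv\alpha_{vu}\in\hh$, where $vu$ is regarded as a translation-invariant field. For fixed $p$, the quotient $\hat\Delta/K_T^\Delta$ is a Lipschitz function of $\hat\Delta(p)\in\mathbb C$ with constant $1/K_T(p)$. Indeed, as functions of $|\hat\Delta|$, the factor $1/K_T^\Delta$ decreases and $|\hat\Delta|/K_T^\Delta$ increases. By \eqref{eq:KT}, $Y$ is therefore Lipschitz on $\hh$ with constant $C\lambda\log(1/T)\le C$.

Fix $u_-\in\Pi_-\hh$. By concavity of $\Phi$, the Lipschitz map $u_+\mapsto u_+-\Pi_+Y(u_-+u_+)$ is strongly monotone on $\Pi_+\hh$, with constant $1$. It thus has a unique zero $u_+=U(u_-)$. The map $U$ is Lipschitz with constant $C$, and $U(0)=0$.

Let $\theta$ be a smooth function with $0\le\theta\le1$, equal to $1$ for $|q|\le1/2$ and to $0$ for $|q|\ge1$. Put $\theta_Q=\theta(-i\nabla_X/Q)$. We define, applying $U$ pointwise in $X$,
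\[
\chi_-=\theta_Q\Pi_-\phi,\qquad\chi^0=\chi_-+U(\chi_-),\qquad\chi=\chi_-+\theta_QU(\chi_-).
\]
By Proposition~\ref{prop:size}, $\sup_X|\chi(X)|_\hh\le C\|\phi\|_\ul\le Q_0$. Moreover $\|\nabla_XU(\chi_-)\|_2+\|\nabla_X\chi\|_2\le C\E$. Since $\|(1-\theta_Q)f\|_2\le2\|\nabla_Xf\|_2/Q$ and $\Pi_+(Y(\chi^0)-\chi^0)=0$, we have
\begin{equation}\label{eq:err}
\|\Pi_-(\phi-\chi)\|_2+\|\Pi_+(Y(\chi)-\chi)\|_2\le C\E/Q .
\end{equation}

Let $\Delta=v\chi$. For each $X$ we use $\Gamma_{\Delta^X}$ as a trial state for $\F^\ti$. The equality case of \eqref{eq:square} gives
\[
F^\ti(T)\le\Phi(\Delta^X)-\frac1{4\lambda}\langle\chi(X),J\chi(X)\rangle_\hh+\frac1{4\lambda}\big|\Pi_+\big(Y(\chi(X))-\chi(X)\big)\big|_\hh^2 .
\]
We average over $X$, subtract the result from \eqref{eq:square}, and use \eqref{eq:err}. This gives
\[
0\ge\F(\Gamma)-F^\ti(T)\ge\Phi(\Delta)-\fint\Phi(\Delta^X)\,dX+\frac1{4\lambda}\|\phi-\chi\|_2^2-\frac{C\E^2}{\lambda Q^2}.
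\]
The scales \eqref{eq:scales} satisfy the hypotheses of Proposition~\ref{prop:lda}. We apply it, together with $[\phi]^2\le2[\chi]^2+CQ_0^2\|\phi-\chi\|_2^2$ and Proposition~\ref{prop:grad}, and find
\[
0\ge\Big(\frac{c\,\epsilon^3}{Q_0^2}-\frac{CQ^4}{T^5}-\frac C{\lambda Q^2}\Big)\E^2
\ge\Big(c\,\tau^{-2+46\kappa}-C\tau^{-5/3-5\kappa}\Big)\E^2 .
\]
Since $51\kappa<1/3$, the last bracket is positive for small $\lambda$. Hence $\E=0$.

It remains to prove \eqref{eq:low}. Let $T<T_*$ and let $\Gamma_*$ be a minimizer at temperature $T_*$, which we now know to be translation-invariant. The entropy is non-negative, so $F(T)\ge F(T_*)=F^\ti(T_*)$. On the other hand, $F^\ti(T)\le F^\ti(T_*)+T_*S(\Gamma_*)$. The entropy of $\Gamma_*$ at momentum $p$ is a decreasing function of $E_\Delta(p)/T_*$, and $E_\Delta\ge|\xi|$. Hence $S(\Gamma_*)\le CT_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
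By Theorem~\ref{thm:main} we may assume $0\le T<T_*$. At $T=0$ we set $K_0^\Delta=E_\Delta$. Let $n\in\{1,2\}$ be the multiplicity of $e_\mu$ and let $Y$ be a normalized eigenfunction. If $n=2$, we take $Y$ proportional to $e^{il\varphi}$, with $l\ne0$ even. Fix $0<\nu<1/200$ such that all other eigenvalues of $\mathcal V_\mu$ are larger than $e_\mu/(1+2\nu)$.

Let $\Gamma_*$ minimize $\F^\ti$. If $n=2$, we minimize only among states with radial $\gamma$ and with $\alpha$ of angular momentum $l$. For translation-invariant states the proof of Lemma~\ref{lem:min} applies also in this sector and at $T=0$; see also \cite{HHSS08,DGHL18}. Thus $\Gamma_*$ exists and equals $\Gamma_\Delta$, where $\Delta=v\phi$ and $\phi=2\lambda Jv\alpha_*$. Moreover $(K_T^\Delta+\lambda V)\alpha_*=0$. The kinetic energy bound, which is uniform for $T\le1$, gives $|\phi|_\hh\le C\lambda$.

\emph{Step 1: a lower bound on the gap.} Let $T_1=\tau^{1+\nu/2}$, $t=\lambda T_1$ and $\ell=\log(1/T_1)$. Consider the pure state with $\hat\alpha(p)=tY(p/|p|)/|\xi|$ for $T_1\le|\xi|\le1/2$ and $\hat\alpha=0$ otherwise, and with $|\hat\gamma-1_{\xi<0}|=(1+O(\lambda^2))|\hat\alpha|^2$. Its energy relative to the Fermi sea is
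\[
(2\pi)^{-d}t^2\big(\ell+\lambda e_\mu\ell^2+O(1)\big)=(2\pi)^{-d}t^2\big(-\nu\ell/2+O(1)\big)\le-t^2 .
\]
The free energy $\Phi(0)$ of the normal state lies at most $CT^2\le C\tau^{2+2\nu}$ below the energy of the Fermi sea. Hence
\begin{equation}\label{eq:trial}
\F(\Gamma_*)\le\Phi(0)-\tfrac12\lambda^2\tau^{2+\nu}.
\end{equation}
(This bound uses only $e_\mu<0$, and $\nu$ can be arbitrarily small.) Since $\F(\Gamma_*)\ge\Phi(0)-|\phi|_\hh^2/(4\lambda)$, we obtain $|\phi|_\hh\ge\tau^{1+\nu}$.

\emph{Step 2: the zeros of the gap.} For $|\xi|\le1/2$ and $k=p/|p|$ we have $|\hat\Delta(p)-\hat\Delta(k)|\le C|\phi|_\hh|\xi|$. Therefore $K_T^\Delta(p)\ge\max\{|\xi|,c|\hat\Delta(k)|\}$. Let $M=\max_\Sp|\hat\Delta|$. Integrating over $\xi$ in the gap equation gives $|\phi|_\hh\le C\lambda M\log(1/M)+C\lambda|\phi|_\hh$. By Step~1 this implies $M\ge c|\phi|_\hh$.

Because $V$ decays exponentially, the restriction of $\hat\Delta/|\phi|_\hh$ to any great circle extends to a holomorphic function of the angle, uniformly bounded in a fixed strip. Apply the Poisson--Jensen inequality on the great circles through a point where $M$ is attained. It follows that $\int_\Sp|\log(|\hat\Delta|/|\phi|_\hh)|\,dk\le C$. Integrating over $\xi$ once more, we obtain, as operators on all of $L^2(\R^d)$,
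\[
A:=v(K_T^\Delta)^{-1}v\le\RR^*\log(1/|\hat\Delta|)\RR+C\le\frac{1+\nu}{\lambda|e_\mu|}\RR^*\RR+C=:A'.
\]

\emph{Step 3: positivity.} We have $\lambda A'^{1/2}JA'^{1/2}=(1+\nu)|e_\mu|^{-1}|\RR|J|\RR|+O(\lambda^{1/2})$. By the choice of $\nu$, this operator has at most $n$ eigenvalues in $(-\infty,-1]$. The same then holds for $\lambda A^{1/2}JA^{1/2}$, since $A^{1/2}$ is a contraction times $A'^{1/2}$. The functions $\alpha_*$ and, for $n=2$, $\overline{\alpha_*}$ are $n$ independent zero modes of $K_T^\Delta+\lambda V$. By the Birman--Schwinger principle, $K_T^\Delta+\lambda V\ge0$ on $L^2(\R^d)$, and these even functions span its kernel.

We now argue as in \cite[Section 4]{DGHL18}. The relative entropy inequality of \cite{FHSS12} states that
\[
\F_0(\Gamma)+\Re\langle\Delta,\alpha\rangle-\Phi(\Delta)\ge\tfrac12\Tro\big[K_T^\Delta(\Gamma-\Gamma_\Delta)^2\big]
\]
for translation-invariant $\Delta$ and $T>0$. It extends to $T=0$ by Fatou's lemma. With $\beta=\alpha-\alpha_*$ and $f_q(r)=e^{iq\cdot r/2}\beta_q(r)$, it gives
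\[
\F(\Gamma)-\F(\Gamma_*)\ge\Tro\big[K_T^\Delta(\gamma-\gamma_*)^2\big]+\sum_q\langle f_q,(K_T^\Delta+\lambda V)f_q\rangle\ge0 .
\]
So $\Gamma_*$ minimizes $\F$. For any other minimizer, $\gamma=\gamma_*$ and every $f_q$ lies in the kernel. Then both $f_q$ and $\beta_q$ are even, which forces $\beta_q=0$ for $q\ne0$.
\end{proof}

\section{Proof of Proposition \ref{prop:lda}}

In this section $\Delta=v\chi$ is as in Proposition~\ref{prop:lda}. We put
\[
\E=\|\nabla_X\chi\|_2,\qquad\Theta=Q^2/T\in[Q,1],\qquad D=-i\nabla,\qquad E=(s^2+\xi^2)^{1/2}.
\]
The kernel $\delta(X,r)$ is a Hermitian $2\times2$ matrix and is even in $r$. Hence $\hat\delta(X,p)$ is Hermitian and even in $p$. For matrix-valued periodic functions we use the inner product $\langle A,B\rangle=\fint\tr A^*B$ and its norm $\|\cdot\|_2$, and we write $\one$ for the constant identity matrix. Let
\[
n(s)=T\,\#\{\omega\in\pi T(2\Z+1)\mid0<\omega<s\},\qquad 0\le n(s)\le s\,1_{s\ge T}.
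\]
For $k\in\Sp$, $\xi\in\R$ and $s>0$ we introduce, on periodic functions,
\begin{gather*}
W^k=2\sigma_3\,k\cdot D,\qquad H^k=\xi\sigma_3+\hat\delta(x,k)+W^k,\qquad R^k=(is-H^k)^{-1},\\
g^k(x)=\big(is-\xi\sigma_3-\hat\delta(x,k)\big)^{-1},\qquad I^k=\langle W^k(g^k)^*,R^kW^kg^k\rangle .
\end{gather*}
The operator $H^k$ differentiates only in the direction $k$. The first lemma reduces the problem to these operators.

\begin{lemma}\label{lem:red}
The integral
\[
D_0=\frac1{2(2\pi)^d}\int_\Sp\int_0^\infty n(s)\int_\R\Re(iI^k)\,d\xi\,ds\,dk
\]
converges absolutely, and $\big|\Phi(\Delta)-\fint\Phi(\Delta^X)\,dX-D_0\big|\le CQ^4T^{-5}\E^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: an exact formula.} We start from
\begin{equation}\label{eq:trace}
\Phi(\Delta)-\Phi(0)=\int_0^\infty n(s)\,\Tro\Big[\frac s{s^2+H_\Delta^2}-\frac s{s^2+H_0^2}\Big]ds .
\end{equation}
The trace equals $\Re i\,\Tro[R^0_s\delta R_s\delta R^0_s]=O(s^{-3})$, so the integral converges. To prove \eqref{eq:trace}, replace $\Delta$ by $t\Delta$ in $H_\Delta$ and differentiate in $t$. The derivative of the trace is $\Re i\,\Tro[\delta R_s^2]=-\partial_s\Re\Tro[\delta(R_s-R_s^0)]$. By \eqref{eq:mats}, the derivative of the right side is thus
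\[
T\sum_{\omega>0}\Re\Tro[\delta(R_\omega-R^0_\omega)]=\Re\langle\Delta,\alpha_{t\Delta}\rangle=\frac d{dt}\Phi(t\Delta).
\]

For $p\in\R^d$ let $H(p)=e^{-ip\cdot x}H_\Delta e^{ip\cdot x}$, acting on periodic functions, and let $R=(is-H(p))^{-1}$. Evaluating the trace in plane waves gives
\[
\Tro\frac s{s^2+H_\Delta^2}=(2\pi)^{-d}\int\Re i\langle\one,R\one\rangle\,dp .
\]
For the field $\Delta^x$, the same formula holds with $\langle\one,R\one\rangle$ replaced by $\tr g(x)$, where $g(x)=(is-\xi(p)\sigma_3-\hat\delta(x,p))^{-1}$. We have $H(p)=\xi(p)\sigma_3+\hat\delta(x,p)+W$, with the symmetric operator
\begin{gather*}
W=\sigma_3(2p\cdot D+D^2)+N,\\
(Nu)(x)=\int\big[\delta(x-r/2,r)u(x-r)-\delta(x,r)u(x)\big]e^{-ip\cdot r}dr .
\end{gather*}
From $R\one=g+RWg$ and $R^*\one=g^*+R^*Wg^*$ we obtain
\begin{equation}\label{eq:two}
\langle\one,R\one\rangle-\fint\tr g=I_1+I_2,\qquad I_1=\langle g^*,Wg\rangle,\quad I_2=\langle Wg^*,RWg\rangle .
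\end{equation}
Consequently,
\begin{equation}\label{eq:exact}
\Phi(\Delta)-\fint\Phi(\Delta^X)\,dX=(2\pi)^{-d}\int_0^\infty n(s)\int\Re i(I_1^{\mathrm{ev}}+I_2)\,dp\,ds ,
\end{equation}
where $I_1^{\mathrm{ev}}(p)=\frac12(I_1(p)+I_1(-p))$.

\emph{Step 2: basic bounds.} Since $\chi_q=0$ for $|q|>Q$, the function $\chi$ is reproduced by convolution in $X$ with a Schwartz function on the scale $1/Q$. For $|t|\le1$ this gives
\[
|\nabla_X^j\chi(x+tr,r)|\le C_jQ^j\langle r\rangle^{d+1}\int Q^d\langle Q(x-y)\rangle^{-d-1}|\chi(y,r)|\,dy .
\]
Together with the decay of $v$, we obtain
\begin{equation}\label{eq:delta}
\begin{aligned}
\sup_x\int\langle r\rangle^2|\nabla_X^j\delta(x+tr,r)|\,dr&\le CQ^{j+1}&&(0\le j\le3),\\
\int\langle r\rangle^2\|\nabla_X^j\delta(\cdot,r)\|_2\,dr&\le CQ^{j-1}\E&&(1\le j\le3).
\end{aligned}
\end{equation}
Let $b(p)=\|N\one\|_2+\|\nabla_X\hat\delta(\cdot,p)\|_2$. By \eqref{eq:delta} and Plancherel's theorem,
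\[
b(p)\le C\E,\qquad\int b(p)^2dp\le C\E^2,\qquad\|N\one\|_\infty\le CQ^2 .
\]
Write $Nu=\int\delta(x-r/2,r)[u(x-r)-u(x)]e^{-ip\cdot r}dr+(N\one)u$, and express $u(x-r)-u(x)$ as an integral of $\nabla u$. The Schur test and \eqref{eq:delta} give
\begin{equation}\label{eq:N}
\|Nu\|_2\le CQ\|\nabla u\|_2+C\min\{Q^2\|u\|_2,\ b(p)\|u\|_\infty\}.
\end{equation}

The matrix $\xi\sigma_3+\hat\delta$ has eigenvalues $\pm(\xi^2+|\hat\Delta|^2)^{1/2}$, so $|g|\le C/E$. We differentiate by means of $\nabla g=g(\nabla\hat\delta)g$, and in each product we estimate one derivative of $\hat\delta$ in $L^2$ and the others in $L^\infty$. For $s\ge T$ this yields
\begin{equation}\label{eq:g}
\|\nabla g\|_2\le\frac{Cb}{E^2},\qquad\|\nabla^jg\|_2\le C\frac{\Theta^{j-1}\E}{E^2}\quad(1\le j\le3).
\end{equation}
The second bound also holds for $g^k$, and all bounds hold for the adjoint matrices. In particular $n(s)|I^k|\le C\E^2E^{-4}1_{s\ge T}$, which proves the absolute convergence of $D_0$. From \eqref{eq:N} and \eqref{eq:g},
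\begin{equation}\label{eq:Wg}
\|Wg-2\sigma_3\,p\cdot Dg\|_2\le C\Theta\E E^{-2}+CbE^{-1}.
\end{equation}

\emph{Step 3: the term $I_1$.} As $g$ is even in $p$, the term $2p\cdot D$ drops out of $I_1^{\mathrm{ev}}$. What remains is $\fint\tr[\nabla g\cdot\sigma_3\nabla g]$ plus
\[
\int\cos(p\cdot r)\fint\tr\big[g(X+r/2)\delta(X,r)g(X-r/2)-g(X)\delta(X,r)g(X)\big]dX\,dr .
\]
For a function $f$ of $X$ put $f_\pm(X)=f(X\pm r/2)-f(X)$. Since $\delta$ is even in $r$, the trace can be replaced by
\[
\tr[g_+\delta g_-]+\tfrac12\tr[(g_++g_-)f],\qquad f=\delta g+g\delta .
\]
Summation by parts gives $\fint\tr[(g_++g_-)f]=-\fint\tr[g_+f_+]$. Every term now contains two differences. By \eqref{eq:delta} and \eqref{eq:g},
\[
|I_1^{\mathrm{ev}}|\le C\|\nabla g\|_2^2+C\E E^{-1}\|\nabla g\|_2\le C\E^2E^{-4}+C\E bE^{-3}.
\]
For $s\le1$ the $p$-integral of the right side is at most $C\E^2s^{-3}$. For $s\ge1$ it is at most $C\E^2s^{-9/4}$, by the Cauchy--Schwarz inequality in the second term. Hence $I_1^{\mathrm{ev}}$ contributes at most $C\E^2/T$ to \eqref{eq:exact}.

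\emph{Step 4: the term $I_2$.} By $\|R\|\le1/s$ and \eqref{eq:Wg},
\[
n(s)|I_2|\le C\langle p\rangle^2\E^2E^{-4}+Cb^2E^{-2}.
\]
The region $E>1/2$ therefore contributes at most $C\E^2$ to \eqref{eq:exact}. The same is true for $D_0$.

Now let $E\le1/2$ and $s\ge T$, and put $k=p/|p|$ and $\xi=\xi(p)$. Then $|p-k|\le CE$. By \eqref{eq:delta},
\[
|\hat\delta(x,p)-\hat\delta(x,k)|\le CEQ,\qquad\|\nabla\hat\delta(\cdot,p)-\nabla\hat\delta(\cdot,k)\|_2\le CE\E .
\]
It follows that $|g-g^k|\le CQ/E$ and $\|\nabla g-\nabla g^k\|_2\le C(E+Q)\E E^{-2}$. Together with \eqref{eq:Wg}, this gives
\begin{equation}\label{eq:c1}
\|Wg-W^kg^k\|_2\le C(E+\Theta)\E E^{-2},\qquad\|Wg\|_2+\|W^kg^k\|_2\le C\E E^{-2},
\end{equation}
and likewise for the adjoint matrices.

Let $y=R^kW^kg^k$. From $[\nabla,R^k]=R^k(\nabla\hat\delta)R^k$ and \eqref{eq:delta}, \eqref{eq:g}, we get $\|\nabla^jy\|_2\le C\Theta^j\E/(sE^2)$ for $0\le j\le2$. Moreover,
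\[
H(p)-H^k=\sigma_3\big(2(p-k)\cdot D+D^2\big)+N+\hat\delta(x,p)-\hat\delta(x,k).
\]
By the resolvent identity, \eqref{eq:N} and $Q\le\Theta$,
\begin{equation}\label{eq:c2}
\|(R-R^k)W^kg^k\|_2\le\frac1s\|(H(p)-H^k)y\|_2\le C\frac{\Theta(E+\Theta)}{s^2E^2}\E .
\end{equation}
Combining \eqref{eq:c1} and \eqref{eq:c2}, and using $E\ge s\ge T$, we find
\[
n(s)|I_2-I^k|\le C\Big(1+\frac\Theta s\Big)\frac{E+\Theta}{E^4}\E^2\le C\frac{\Theta^2}{T^2}\frac{\E^2}{E^3}.
\]
Finally, $dp=\frac12(1+O(E))\,d\xi\,dk$, and the term $O(E)$ produces an error of the same form. Since $\int_T^\infty\int_\R E^{-3}d\xi\,ds\le C/T$, the total error is at most $C\Theta^2T^{-3}\E^2=CQ^4T^{-5}\E^2$.
\end{proof}

The second lemma is the source of the positive term. It needs no smallness of the field or of its gradient relative to $T$.

\begin{lemma}\label{lem:line}
We have $D_0\ge cQ_0^{-2}[\chi]^2$.
\end{lemma}

\begin{proof}
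Fix $k\in\Sp$. Let $\zeta(x)=-i\hat\Delta(x,k)$, and let a prime denote the derivative $2k\cdot\nabla$. Along a line $t\mapsto x+2tk$ we have
\[
is-H^k=e^{-i\xi t}\,i\sigma_3(\partial_t-M)\,e^{i\xi t},\qquad M=\begin{pmatrix}-s&\zeta\\ \overline\zeta&s\end{pmatrix}.
\]
The matrix $M$ is Hermitian, with eigenvalues $\pm m$, where $m=(s^2+|\zeta|^2)^{1/2}$.

\emph{Step 1: the Lyapunov exponent.} If $\psi'=M\psi$, then $a=\psi_1/\psi_2$ solves the Riccati equation
\begin{equation}\label{eq:ric}
a'=\zeta-2sa-\overline\zeta a^2 .
\end{equation}
On the unit circle, $(|a|^2)'=-4s$. The forward flow over a fixed time thus maps the unit disc into a smaller disc, and is a strict contraction for the hyperbolic metric. Hence on each line there is exactly one solution with $|a|<1$ for all times. These solutions define a continuous periodic function $a(x)$ with $\sup|a|<1$. The construction works for $\Re s>0$, so $a$ is holomorphic in $s$. Also $|a|\le\|\zeta\|_\infty/(2s)$ for $s>0$. The backward flow gives in the same way a solution with $\sup|\psi_2/\psi_1|<1$.

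Because $(|\psi_2|^2-|\psi_1|^2)'=2s|\psi|^2$, the corresponding solutions $\psi$ decay exponentially as $t\to-\infty$ and $t\to+\infty$, respectively. Let $P(x)$ be the projection onto the first along the second. The Green function of $\partial_t-M$ decays exponentially, and its one-sided limits on the diagonal are $1-P$ and $-P$. So the Green function $\mathsf G_x(t,t')$ of $i\sigma_3(\partial_t-M)$ has a trace that is continuous across the diagonal, with $\tr\mathsf G_x(0,0)=i\tr[P(x)\sigma_3]$. Since $(R^k\one)(x)=\int\mathsf G_x(0,t)e^{i\xi t}dt$, Fourier inversion gives
\[
\int_\R\Re i\langle\one,R^k\one\rangle\,d\xi=-2\pi\Re\fint\tr[P\sigma_3].
\]
The integrand on the left is non-negative, so the integral converges absolutely.

Let $u=(a,1)^T$ and $w=s+\overline\zeta a$, so that $u'=(M-w)u$. Write $P=u\tilde u$, with a row vector $\tilde u$ such that $\tilde uu=1$. From $P'=[M,P]$ we get $\tilde u'=-\tilde u(M-w)$. Differentiating the equation for $u$ with respect to $s$ then gives
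\[
(\tilde u\,\partial_su)'=-\tilde u\sigma_3u-\partial_sw .
\]
The left side has mean zero. With $\Lambda(s)=\Re\fint w$ we conclude that
\[
\int_\R\Re i\langle\one,R^k\one\rangle\,d\xi=2\pi\,\partial_s\Lambda(s).
\]
A direct computation gives $\int\Re i\tr g^k\,d\xi=2\pi s/m=2\pi\,\partial_sm$.

The identity \eqref{eq:two} holds also for $H^k$, with $I_1$ replaced by $\langle(g^k)^*,W^kg^k\rangle$ and $I_2$ by $I^k$. The first of these terms is odd in $k$, and cancels when we add the directions $k$ and $-k$. Put
\[
\Xi_k(s)=\fint m\,dx-\Lambda(s).
\]
This function is $O(1/s)$ as $s\to\infty$. Integrating over $s$, we obtain
\begin{equation}\label{eq:D0}
D_0=\frac1{2(2\pi)^{d-1}}\,T\sum_{\omega>0}\int_\Sp\Xi_k(\omega)\,dk .
\end{equation}

\emph{Step 2: positivity.} We have $(\log|u|)'=u^*Mu/|u|^2-\Re w$. Hence $\Lambda=\fint u^*Mu/|u|^2$. The eigenvector of $M$ for the eigenvalue $m$ is $(a_0,1)^T$, with $a_0=\zeta/(m+s)$. Therefore
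\begin{equation}\label{eq:Xi}
\Xi_k(s)=\fint\frac{2m\,|a-a_0|^2}{(1+|a|^2)(1+|a_0|^2)}\,dx\ge\frac s2\|a-a_0\|_2^2 .
\end{equation}
In particular, all terms in \eqref{eq:D0} are non-negative.

Choose $C_0\ge1$, depending only on $V$, such that $2\|\zeta\|_\infty\le C_0Q_0$, and let $C_0Q_0\le s\le(C_0+7)Q_0$. Then $|a_0|\le1/4$. The right side of \eqref{eq:ric} vanishes at $a_0$, so
\[
|a'|=|a-a_0|\,|2s+\overline\zeta(a+a_0)|\le3s|a-a_0| .
\]
Since $\zeta=2sa_0/(1-|a_0|^2)$, it follows for $t>0$ that
\[
\|\zeta(\cdot+2tk)-\zeta\|_2\le Cs\|a_0(\cdot+2tk)-a_0\|_2\le Cs(2+3st)\|a-a_0\|_2 .
\]
We take $t=1/Q_0$. For $|q|\le Q_0$ we then have $|e^{2itk\cdot q}-1|\ge c|k\cdot q|/Q_0$. By \eqref{eq:Xi},
\[
\Xi_k(s)\ge cQ_0^{-3}\sum_{|q|\le Q_0}|k\cdot q|^2|\widehat{v\chi_q}(k)|^2 .
\]
As $T\le Q_0$, the interval of admissible $s$ contains at least $cQ_0/T$ Matsubara frequencies. The claim now follows from \eqref{eq:D0}.
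\end{proof}

Lemma~\ref{lem:red} and Lemma~\ref{lem:line} together prove Proposition~\ref{prop:lda}.

\end{document}
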